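\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{corollary}{\bf Corollary}

\def\field{{\mathbb K}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\End{{\rm End}}

\title{Boundedness and fibrations for postcritically finite endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\section{Overview}
Critical orbit relations are plentiful in one variable, and scarce in several. We consider endomorphisms $f$ of complex projective space $X=\P^N$ given by forms of degree $d\geq 2$; these constitute a variety $\End_d^N$. The {\em postcritical set} of $f$ is
$$P_f=\bigcup_{n\geq 1}f^n({\rm Crit}\,f),$$
and $f$ is {\em postcritically finite} if this set is algebraic. In that case $\deg P_f$, the sum of the degrees of its components, controls the preperiod and the period of every critical component.

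For $N=1$, Thurston's theorem \cite{DH} shows that a bound on $\deg P_f$ leaves only finitely many conjugacy classes, apart from the flexible Latt\`es maps. Epstein \cite{E} deduced this from $p$-adic integrality for polynomials of prime power degree. There is, however, no bound on $\deg P_f$ in terms of $d$. We prove that for $N\geq 2$ there is such a bound, unless the map is assembled from dynamics of lower dimension.

We say that $f$ is {\em fibered} if there are a finite surjective morphism $\pi:Y\to X$ from a normal projective variety, an endomorphism $g$ of $Y$, and a dominant rational map $p:Y\dashrightarrow S$ with $0<\dim S<N$, such that
$$\pi\circ g=f^r\circ\pi\;\;\mbox{ and }\;\; p\circ g=\phi\circ p$$
for some $r\geq 1$ and some rational self-map $\phi$ of $S$.

\begin{theorem} \label{pcf}
For $N,d\geq 2$ there is a constant $M=M(N,d)$ such that every postcritically finite $f\in\End_d^N$ either is fibered or satisfies $\deg P_f\leq M$.
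\end{theorem}

The same argument bounds periodic hypersurfaces. Here and below, hypersurfaces are irreducible.

\begin{theorem} \label{periodic}
For $N,d\geq 2$ there is a constant $M'=M'(N,d)$ with the following property. If $f\in\End_d^N$ is neither fibered nor postcritically finite, then $f$ has only finitely many periodic hypersurfaces, and the sum of their degrees is at most $M'$.
\end{theorem}

Call a postcritically finite map {\em rigid} if it lies in no irreducible algebraic family of postcritically finite maps which meets a second conjugacy class. From now on $N\geq 2$.

\begin{corollary} \label{families}
The postcritically finite maps in $\End_d^N$ which are not fibered lie in finitely many algebraic families of postcritically finite maps. In particular, up to conjugacy, only finitely many of them are rigid.
\end{corollary}

\noindent{\bf Proof: } The pairs $(f,[s])$, where $s\neq 0$ is a form of degree $M$ vanishing on $P_f$, make up a Zariski closed set. Its projection to $\End_d^N$ is closed, and consists precisely of the postcritically finite maps with $\deg P_f\leq M$. This projection has finitely many irreducible components. $\Box$

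\bigskip
We also obtain a restriction, of Andr\'e--Oort type, on the families in which postcritically finite maps can accumulate.

\begin{corollary} \label{special}
Let ${\cal Z}\subseteq\End_d^N$ be an irreducible subvariety in which the postcritically finite maps are Zariski dense. Then either every map in ${\cal Z}$ is postcritically finite, or every map in some dense Zariski open subset of ${\cal Z}$ is fibered.
\end{corollary}

The closest earlier results concern ${\cal Z}=\End_d^N$. Ingram, Ramadas and Silverman \cite{IRS} asked whether the postcritically finite maps lie in a proper subvariety, and proved this for preperiod at most $2$ when $d\geq 3$. Gauthier, Taflin and Vigny \cite{GTV} settled the question, using arithmetic equidistribution and an open subset of the support of the bifurcation measure; their theorem does not identify the subvariety. Corollary \ref{special} constrains all the components of the Zariski closure, and their non-density theorem follows from it. Indeed, a fibered map has periodic subvarieties of intermediate dimension, namely the images under $\pi$ of the components of the fibers of $p$ through general periodic points of $g$. A postcritically finite map has a periodic hypersurface. By a theorem of Fakhruddin \cite{F}, a very general map has neither.

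Related questions of sparsity are treated in \cite{GT}, and for polynomial skew products in \cite{NZ}. Theorem \ref{periodic} may be compared with Cantat's theorem on totally invariant hypersurfaces \cite{Ca}, and with Zhong's work on polynomial maps of the plane with many periodic curves \cite{Z}.

Fibered maps must be excluded. If $\phi$ is a rational map of degree $d$, then $\phi\times\cdots\times\phi$ descends from $Y=(\P^1)^N$ to the symmetric power $\P^N$. The resulting map has a periodic hyperplane for each periodic point of $\phi$. If $\phi$ is postcritically finite then so is its symmetric power, with a postcritical hyperplane for each point of $P_\phi$ (see \cite{IRS}). On $\P^2$ a fibered map preserves a pencil or a web of curves; for the classification of such maps see \cite{DJ,FP}.

Our constants are not effective. We do not decide which of the families in Corollary \ref{families} reduce to single conjugacy classes; for a class of polynomial endomorphisms, rigidity is proved in \cite{I}.

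The idea of the proof is as follows. Let $C$ be a critical component with a long orbit. A hypersurface $\Gamma$ crosses $C$ often, and each crossing makes $f^a(\Gamma)$ tangent to $f^a(C)$. If $\deg f^a(\Gamma)$ is comparable to $\deg\Gamma$, as happens on average along a cycle, then $f^a$ is far from injective on $\Gamma$. Unless the same is true on $C$, it follows that $\Gamma$ is often tangent to the other components of $f^{-a}(f^a(C))$. Frequent tangency forces $\Gamma$ to satisfy a differential equation, and the equation leads to a fibration.

Several ingredients are borrowed. The use of differential equations to confine curves of small genus goes back to Bogomolov \cite{Bo}. Tangencies are counted by an auxiliary polynomial on the space of contact elements in \cite{ESZ}, and Lemma \ref{tangent} is a dynamical counterpart of the estimates of Corvaja and Zannier \cite{CZ} for curves in tori. The recurrence argument of Lemma \ref{generic} is standard for Noetherian spaces \cite{Gi}.

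\section{Fibrations}

We identify the projectivized cotangent bundle of $X$ with the flag variety
$$\F=\{(x,\xi)\in\P^N\times\check\P^N:\ \xi\cdot x=0\},$$
of dimension $2N-1$. For a hypersurface $\Gamma$, let $\hat\Gamma\subset\F$ be the closure of the set of its tangent hyperplanes. Away from the critical set, $f$ lifts to a map $\hat f$ of $\F$ which is a projective isomorphism on each fiber. If $\Gamma$ is not critical, then $\hat f$ sends $\hat\Gamma$ to $\widehat{f(\Gamma)}$. By the projection formula,
\begin{equation} \label{degree}
\deg(f^n|_\Gamma)\cdot\deg f^n(\Gamma)=d^{(N-1)n}\deg\Gamma.
\end{equation}
Since $1\leq\deg(f|_\Gamma)\leq d^N$, it follows that
\begin{equation} \label{step}
d^{-1}\deg\Gamma\leq\deg f(\Gamma)\leq d^{N-1}\deg\Gamma.
\end{equation}

The following observation is essentially Kostant's \cite{K}.

\begin{lemma} \label{rankone}
Let $G$ be a proper algebraic subgroup of ${\rm GL}_N(\C)$ whose Lie algebra $\mathfrak g$ contains a projection of rank one. Then $G$ permutes a nonempty finite set of subspaces different from $0$ and $\C^N$.
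\end{lemma}

\noindent{\bf Proof: } Write the projection as $v\otimes\varphi$. Its adjoint action splits $\mathfrak g$ as $(V\otimes\varphi)\oplus{\mathfrak g}_0\oplus(v\otimes\Phi)$, with $V\subseteq\ker\varphi$ and $\Phi\subseteq v^\perp$, and the subspace $\C v+V$ is $\mathfrak g$-stable. If $\mathfrak g$ acted irreducibly we would have $V=\ker\varphi$, and dually $\Phi=v^\perp$, whence ${\mathfrak g}={\mathfrak{gl}}_N$. Thus the action is reducible.

If the action is not semisimple, we take its socle. If it is semisimple, then $v\otimes\varphi$ acts nontrivially on exactly one summand of a decomposition into irreducibles. There are then at least two isotypic components, and $G$ permutes them. $\Box$

\bigskip
We shall use two facts about a foliation $\cal F$ on a normal projective variety $Y$ of dimension $N$, with ample class $H$.
\begin{itemize}
\item If $\cal F$ is tangent to infinitely many prime divisors, then it has a nonconstant rational first integral. This is the Darboux--Jouanolou theorem; see \cite{CMS} for arbitrary codimension.
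\item Among the subfoliations of $\cal F$ with algebraic leaves there is a greatest one \cite{LPT}, and its rank is positive if $K_{\cal F}\cdot H^{N-1}<0$ \cite{BM,CP}.
\end{itemize}

\begin{proposition} \label{cone}
Assume that $f$ is not postcritically finite, and that some irreducible subvariety $W\neq\F$ which dominates $X$ is periodic under $\hat f$. Then $f$ is fibered.
\end{proposition}

\noindent{\bf Proof: } We may freely replace $f$ by an iterate, so we assume that $W$ is invariant. Let $C$ be a critical component which is not preperiodic. Its images are distinct, and its successive preimages have no common components. Consequently:
\begin{itemize}
\item[$(*)$] For every dense Zariski open set $U$ there is a prime divisor $B$ meeting $U$ such that, for all large $n$, the map $f^n$ ramifies along $B$, and the divisors $f^n(B)$ are distinct and meet $U$.
\end{itemize}
Near a general point of $B$, in suitable coordinates on source and target, $f^n$ has the form $(z,y)\mapsto(z,y^e)$ with $z\in\C^{N-1}$ and $e\geq 2$.

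We first find an invariant distribution. The general fibers $W_x$ have the same pure dimension and degree, so $\hat f(W_x)=W_{f(x)}$. By Rosenlicht's theorem, the projective equivalence classes of the general fibers are separated by rational functions of $x$ which depend only on the class. These functions are $f$-invariant. They are therefore constant, since $f$ multiplies the degree of a polar divisor by $d$. Thus, over some dense open $U$, all the $W_x$ are equivalent to a fixed $W_0$. The frames carrying $W_0$ to $W_x$ form a principal bundle over $U$ whose group $G\neq{\rm GL}_N(\C)$ is the stabilizer of $W_0$.

Apply $(*)$, fix $z$, and express $Df^n$ in local holomorphic sections of this bundle. For small $y\neq 0$ we obtain an element
$$A(y)=P(y^e)\,\Delta(y)\,Q(y)\in G,\qquad\Delta(y)={\rm diag}(1,\ldots,1,ey^{e-1}),$$
where $P$ and $Q$ are holomorphic and invertible at $0$. In $yA^{-1}A'\in\mathfrak g$, the term coming from $Q$ is $O(y)$. So is the term coming from $P$, which is $O(y^e)$ before conjugation by $\Delta$. Letting $y\to 0$, we find that $\mathfrak g$ contains $Q(0)^{-1}{\rm diag}(0,\ldots,0,e-1)Q(0)$.

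Lemma \ref{rankone} now attaches to each $x\in U$ a finite set of subspaces of $T_xX$. These form a finite cover of $U$, to which $f$ lifts rationally. After passing to an iterate, some component is invariant. Let $\pi:Y\to X$ be the normalization of $X$ in the function field of that component. Then $f$ lifts to a finite endomorphism $g$ of $Y$ which preserves the tautological distribution $V$, and $0<{\rm rank}\,V<N$. Note that $(*)$ holds for $g$, since we may remove the branch locus of $\pi$ from $U$.

Next we find an invariant foliation $\cal F$ with $0<{\rm rank}\,{\cal F}<N$. If the iterated brackets of $V$ do not span the general tangent space, we take the foliation they generate. Otherwise, let $\omega:\Lambda^2V\to TY/V$ be the form induced by the bracket. Choose a smooth open set $U$ on which $V$ is a subbundle, its iterated brackets span, and $\ker\omega$ has constant rank. Apply $(*)$, and let $\ell$ be the kernel of $Dg^n$ at a general point of $B$. The image of $Dg^n$ is the tangent space of $g^n(B)$, and this cannot contain $V$, because the brackets span. Hence $Dg^n$ induces a surjection, and so an isomorphism, on $TY/V$. It follows that $\ell\subseteq V$, and then by naturality of $\omega$ that $\ell\subseteq\ker\omega$. We take ${\cal F}=\ker\omega$, which is integrable by the Jacobi identity.

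The determinant of $Dg$ on $\cal F$ gives $K_{\cal F}\sim g^*K_{\cal F}+R$ with $R\geq 0$. If $H$ is the pullback of the hyperplane class, then
$$(d-1)\,K_{\cal F}\cdot H^{N-1}=-R\cdot H^{N-1}.$$
If $R\neq 0$, the greatest subfoliation of $\cal F$ with algebraic leaves has positive rank. By maximality it is $g$-invariant, so its space of leaves provides $p$. If $R=0$, then $Dg^n$ is injective on $\cal F$ at the general point of every divisor. Thus $\cal F$ is tangent to all the divisors $g^n(B)$ of $(*)$, for large $n$. The field of first integrals of $\cal F$ then has transcendence degree strictly between $0$ and $N$. It is stable under $g^*$, and again provides $p$. $\Box$

\begin{lemma} \label{bdd}
Assume that $f$ has a critical component $C$ which is not preperiodic, and that the degrees of the $f^a(C)$ are bounded. Then $f$ is fibered.
\end{lemma}

\noindent{\bf Proof: } Let $m$ be a bound, and let $\cal C$ be the Zariski closure of $\{f^a(C)\}$ in the variety of hypersurfaces of degree at most $m$. Fix $b$ with $d^b>m^3$. The condition $\deg f^b(\Gamma)\leq m$ is closed, so it holds for every $\Gamma\in\cal C$. By (\ref{degree}), for general $x\in\Gamma$, the fiber of $f^b$ through $x$ contains at least $d^{(N-1)b}/m$ points of $\Gamma$.

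Suppose that $\dim{\cal C}\geq 2$. The pairs $(\Gamma,x)$ with this property then form a constructible set of dimension greater than $N$, so some $x$ occurs with infinitely many $\Gamma$. Two of these, say $\Gamma\neq\Gamma'$, contain the same points of the fiber. But $\Gamma\cap\Gamma'$ has dimension $N-2$ and degree at most $m^2$, so it contains at most $m^2d^{(N-2)b}$ points of any fiber of $f^b$. This contradicts the choice of $b$.

Thus $\dim{\cal C}=1$. The closure of $\bigcup_a\widehat{f^a(C)}$ therefore has dimension $N<2N-1$, and it dominates $X$. Its dominating components are mapped to one another by $\hat f$, so Proposition \ref{cone} applies to one of them. $\Box$

\section{Averages}

Let $\tilde\Gamma$ be the normalization of a hypersurface $\Gamma$, and let $H$ denote the hyperplane class or its pullback. By a {\em place} of $\Gamma$ we mean a prime divisor of $\tilde\Gamma$. Its {\em center} is its image in $X$, which has codimension $2$. The {\em size} of a Weil divisor $Z$ on $\tilde\Gamma$ is
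$$|Z|=\frac{Z\cdot H^{N-2}}{\deg\Gamma}.$$
For a divisor $Z$ on the normalization of $f(\Gamma)$, the projection formula gives
\begin{equation} \label{size}
|f^*Z|=d\,|Z|.
\end{equation}
Let $\kappa(\Gamma)$ be the size of a canonical divisor of $\tilde\Gamma$. By adjunction $\kappa(\Gamma)\leq\deg\Gamma-N-1$, and by the ramification formula $\kappa(\Gamma)\geq d\,\kappa(f(\Gamma))$. We call $\Gamma$ {\em admissible} if
$$\kappa(\Gamma)\leq\kappa_0=(N+1)(d-2).$$
Critical components, periodic hypersurfaces, and images of admissible hypersurfaces are all admissible.

Now consider a sequence $f_k\in\End_d^N$. Fix a nonprincipal ultrafilter; limits in $k$, and the phrase ``almost all $k$'', refer to it. The sequence defines an endomorphism $f$ over the ultrapower $\field$ of $\C$. This field is abstractly isomorphic to $\C$, so the previous section applies to $f$.

Any finite collection of varieties and maps over $\field$ is defined over a finitely generated subring, and so specializes to such a collection over $\C$ for almost all $k$. Constructible properties, such as geometric irreducibility, dimension and degree, are preserved. In particular, if $f$ is fibered then so are almost all $f_k$. Similarly, if $f$ is postcritically finite then so are almost all $f_k$, with $\deg P_{f_k}$ bounded.

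By a {\em test sequence} we mean a sequence of nonempty finite sets ${\cal O}_k$ of admissible hypersurfaces such that
\begin{equation} \label{spread}
\#{\cal O}_k\cdot\min_{\Gamma\in{\cal O}_k}\deg\Gamma\to\infty
\end{equation}
and such that one of the following holds:
\begin{itemize}
\item each ${\cal O}_k$ is a union of cycles of $f_k$;
\item each ${\cal O}_k$ consists of distinct hypersurfaces $f_k^i(\Gamma_k)$, $0\leq i<T_k$, where $T_k\to\infty$ and $\deg f_k^{T_k}(\Gamma_k)$ is bounded.
\end{itemize}
Our results all follow from one statement.

\begin{proposition} \label{main}
If there is a test sequence, then $f$ is postcritically finite or fibered.
\end{proposition}

Until this is proved, we fix a test sequence and assume that $f$ is neither postcritically finite nor fibered. For a bounded function $\varphi$ of $k$ and of a hypersurface $\Gamma$, set
$$\E\,\varphi=\lim_k\frac{1}{\#{\cal O}_k}\sum_{\Gamma\in{\cal O}_k}\varphi(k,\Gamma).$$
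We suppress $k$ from the notation. Thus $\Gamma$ is a random hypersurface, all other subvarieties that we name are defined over $\field$, and these subvarieties and $f$ are replaced by their specializations whenever they are compared with $\Gamma$. The resulting probability is finitely additive, which is all that we use.

In either case of the definition we have
\begin{equation} \label{mean}
\E\,\varphi(f(\Gamma))=\E\,\varphi(\Gamma)\;\;\mbox{ and }\;\;\E\log\frac{\deg f^a(\Gamma)}{\deg\Gamma}\leq 0
\end{equation}
for every $a\geq 1$. The logarithm is bounded by (\ref{step}); its sum telescopes for $a=1$, and the general case follows by invariance. By (\ref{spread}), any given hypersurface over $\field$ equals $\Gamma$ with probability zero.

\begin{lemma} \label{generic}
For every proper closed subset $W\subset\F$, almost surely $\hat\Gamma\not\subseteq W$.
\end{lemma}

\noindent{\bf Proof: } Otherwise, choose an irreducible $W\neq\F$ of least dimension which contains $\hat\Gamma$ with some probability $\theta>0$. By the last remark, $W$ dominates $X$. Its images under the iterates of $\hat f$ have the same dimension, and by (\ref{mean}) each has probability at least $\theta$. Two distinct images intersect in a set of smaller dimension, which has probability zero. Hence there are only finitely many images, and one is periodic, contrary to Proposition \ref{cone}. $\Box$

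\bigskip
For a constructible set $S\subset X$ which is not dense, let $r(\Gamma,S)$ be the total size of the places of $\Gamma$ {\em centered in} $S$, meaning that the generic point of the center lies in $S$. This quantity is bounded, provided we set it equal to $0$ on the null event $\Gamma\subseteq\overline S$. We use the same convention for similar quantities below.

\begin{lemma} \label{base}
If $\Sigma\subset X$ is closed of codimension at least $2$, then
$$\E\,r(\Gamma,f^{-i}(\Sigma))=o(d^i)\;\;\mbox{ as }\;i\to\infty.$$
\end{lemma}

\noindent{\bf Proof: } For an irreducible $q$ of codimension $2$, let $m_q(\Gamma)$ be the multiplicity of $\Gamma$ along $q$, and let $\beta_q=\E\,(m_q(\Gamma)/\deg\Gamma)\leq 1$. Since the number of branches is at most the multiplicity, $\E\,r(\Gamma,q)\leq\beta_q\deg q$.

Let $Q$ be a finite set of such $q$, of total degree $\deg Q$. Intersecting with a general plane, we find that
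$$\sum_{q\in Q}\frac{m_q(\Gamma)}{\deg\Gamma}\,\frac{m_q(\Gamma')}{\deg\Gamma'}\,\deg q$$
is at most $1$ if $\Gamma\neq\Gamma'$, by B\'ezout's theorem, and at most $1+\deg Q/\deg\Gamma$ if $\Gamma=\Gamma'$, by the genus formula. Averaging over ${\cal O}_k\times{\cal O}_k$ and using (\ref{spread}), we obtain $\sum_{q\in Q}\beta_q^2\deg q\leq 1$.

Given $\epsilon>0$, we may therefore choose $Q$ with $\sum_{q\notin Q}\beta_q^2\deg q\leq\epsilon^2$. The components of $f^{-i}(\Sigma)$ of codimension $2$ have total degree at most $d^{2i}\deg\Sigma$. By the Cauchy--Schwarz inequality,
$$\E\,r(\Gamma,f^{-i}(\Sigma))\leq\deg Q+\epsilon\,d^i\sqrt{\deg\Sigma}.$$
$\Box$

\section{Tangency}

We first show that $\Gamma$ meets a given hypersurface at many general places. We use the theorem of Brownawell and Masser \cite{BrM}. Suppose that $\nu$ rational functions on a smooth projective curve of genus $\gamma$ sum to zero, that no nonempty proper subsum vanishes, and that their zeros and poles lie in a set of $\sigma$ points. Then the ratio of any two has degree at most $\nu^2(\sigma+2\gamma)$.

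Fix a homogeneous lift $F$ of $f$.

\begin{lemma} \label{many}
Let $C$ be a hypersurface which is not periodic. There is $c>0$ such that, for every closed $\Sigma\subset X$ of codimension at least $2$, almost surely
$$\sum_{j=0}^{2N}r(f^j(\Gamma),C\setminus\Sigma)\geq c.$$
\end{lemma}

\noindent{\bf Proof: } Let $s$ be an equation of $C$. The forms $s\circ F^j$ are pairwise coprime, so the rational functions
$$u_j=\frac{s\circ F^j}{s^{d^j}},\qquad 1\leq j\leq N+1,$$
are multiplicatively independent modulo constants. They are algebraically dependent. Choose a polynomial relation among them with the least possible number $\nu$ of terms. No nonempty proper subsum vanishes, and the ratio $w$ of the first two terms is nonconstant.

The functions $w_j=w\circ f^j$, for $0\leq j<N$, are algebraically independent. Otherwise some $w_j$ would be algebraic over the field generated by its predecessors. The algebraic closure of that field in $\field(X)$ would then be stable under $f^*$, and $f$ would be fibered.

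Write $h(u,\Gamma)$ for the size of the polar divisor of a function $u$ on $\tilde\Gamma$. The affine coordinates satisfy $\sum_l h(x_l/x_0,\Gamma)\geq 1$. Each of them is a root of a fixed polynomial over $\field[w_0,\ldots,w_{N-1}]$, whose leading coefficient almost surely does not vanish on $\Gamma$. Hence there is $c_1>0$ such that $\max_jh(w_j,\Gamma)\geq c_1$ almost surely. By (\ref{size}) and (\ref{mean}), for each $i$ we have almost surely
$$\max_{0\leq j<N}h(w\circ f^{i+j},\Gamma)\geq c_1d^i.$$

Compose our relation with $f^{i+j}$, and restrict it to the curve cut on $\tilde\Gamma$ by $N-2$ general hyperplanes. This curve is smooth, and its genus satisfies
$$2\gamma=(\kappa(\Gamma)+N-2)\deg\Gamma+2\leq(\kappa_0+N)\deg\Gamma.$$
Almost surely no proper subsum vanishes on it. The zeros and poles of the terms lie over $f^{-i}(C)\cup\cdots\cup f^{-(i+2N)}(C)$. The theorem of Brownawell and Masser, followed by (\ref{size}), gives
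\begin{eqnarray*}
\frac{c_1d^i}{\nu^2}-(\kappa_0+N)&\leq&\sum_{j=0}^{2N}r(\Gamma,f^{-(i+j)}(C))\\
&\leq& d^{i+2N}\sum_{j=0}^{2N}r(f^{i+j}(\Gamma),C\setminus\Sigma)+\sum_{j=0}^{2N}r(\Gamma,f^{-(i+j)}(\Sigma)).
\end{eqnarray*}
Set $c=c_1/(2\nu^2d^{2N})$. By Lemma \ref{base} and Markov's inequality, the probability that the asserted inequality fails for $f^i(\Gamma)$ tends to $0$ as $i\to\infty$. By (\ref{mean}), this probability does not depend on $i$. $\Box$

\bigskip
A {\em line field} along a hypersurface $B$ assigns to the general point $x\in B$ a line $\ell(x)\subset T_xX$ depending rationally on $x$. Let $Z$ be a place of $\Gamma$ centered in the domain of $\ell$. We say that $\Gamma$ is {\em transverse} to $\ell$ at $Z$ if, at the general point of $Z$, the map $\tilde\Gamma\to X$ is an immersion whose tangent hyperplane does not contain $\ell$. The next estimate is the heart of the paper.

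\begin{lemma} \label{tangent}
Let $B$ be a hypersurface which is neither periodic nor of the form $f^j(C')$ with $C'$ a critical component and $j\geq 1$. Let $\ell$ be a line field along $B$, and let $\epsilon>0$. There is a proper closed subset $\Sigma\subset B$, outside which $\ell$ is defined, such that the total size $t(\Gamma)$ of the places centered in $B\setminus\Sigma$ at which $\Gamma$ is not transverse to $\ell$ satisfies $\E\,t(\Gamma)\leq\epsilon$.
\end{lemma}

\noindent{\bf Proof: } Let $s$ be an equation of $B$, and represent $\ell$ by a vector $v(x)$ of forms of equal degree, not parallel to $x$ at the general point of $B$. Fix a large $n$. Implied constants will depend only on $N$, $d$, $s$ and $v$.

Let $\Sigma$ consist of the points of $B$ where $v(x)$ is parallel to $x$, those which are critical values of $f^n$, and those which lie in $f^{-j}(B)$ for some $0<j<n$. By our hypotheses, $\Sigma\neq B$. For $0\leq i<n$, the pullback of $\ell$ by $f^i$ is represented on $f^{-i}(B\setminus\Sigma)$ by
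$$v_i(x)={\rm adj}(DF^i(x))\;v(F^i(x)),$$
whose degree is $O(d^i)$. The set
$$Y_i=\{(x,\xi)\in\F:\ s(F^i(x))=0,\ \ \xi\cdot v_i(x)=0\}$$
is the intersection of two divisors without common component, of bidegrees $(O(d^i),0)$ and $(O(d^i),1)$.

We construct an auxiliary section of a power of $L={\cal O}_\F(A,1)$, where $A\geq 1$ is an integer. Let $H$ and $\check H$ be the two hyperplane classes on $\F$. The product $H^j\check H^{2N-1-j}$ is $1$ for $j=N-1,N$, and is $0$ otherwise. Hence
$$L^{2N-1}\geq A^N\;\;\mbox{ and }\;\;L^{2N-3}\cdot Y_i=O(d^{2i}A^{N-2}+d^iA^{N-1}).$$
The Lie algebra ${\mathfrak{sl}}_{N+1}$ acts on the sections of $L^m$, and spans every tangent space of $\F$. Given a component $Y$ of $Y_i$, choose elements $\partial_1,\partial_2$ which span the normal space at its general point. A section $P$ vanishes to order at least $\mu$ along $Y$ as soon as $\partial_1^\alpha\partial_2^\beta P$ restricts to zero on $Y$ for all $\alpha+\beta<\mu$. For large $m$, vanishing to order at least $m/d^i$ along every component of $Y_i$, for all $i<n$, therefore imposes
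$$O\left(\sum_{i<n}\frac{m^2}{d^{2i}}\;m^{2N-3}\,L^{2N-3}\cdot Y_i\right)=O\left(m^{2N-1}(nA^{N-2}+A^{N-1})\right)$$
linear conditions. On the other hand, $h^0(\F,L^m)$ is asymptotically at least $m^{2N-1}A^N/(2N-1)!$. Thus we may choose $A=O(\sqrt n)$, and then $m$, so that these conditions have a nonzero solution $P(x,\xi)$.

Locally on the smooth locus of $\tilde\Gamma$, write the map to $X$ as a vector $x$ of functions of $N-1$ coordinates. The signed maximal minors of the matrix formed by $x$ and its partial derivatives give a vector $\xi$ of sections of $K_{\tilde\Gamma}+NH$. It represents the tangent hyperplane where the map is an immersion, and vanishes elsewhere. By Lemma \ref{generic}, $P(x,\xi)$ is almost surely not identically zero on $\tilde\Gamma$. Its divisor has size at most $m(A+N+\kappa_0)$.

Suppose that a place $Z$ of $\Gamma$ lies over one of the places counted by $t(f^i(\Gamma))$, where $i<n$. Then $f^i$ is \'etale at the general point of its center, so $\Gamma$ is not transverse at $Z$ to the pullback of $\ell$. Either $\xi$ vanishes on $Z$, or $(x,\xi)$ maps $Z$ into $Y_i$. In both cases $P(x,\xi)$ vanishes on $Z$ to order at least $m/d^i$.

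These places are unramified over $f^i(\Gamma)$, so by (\ref{size}) their total size is $d^i\,t(f^i(\Gamma))$. By the choice of $\Sigma$, no place occurs for two values of $i$. Consequently, almost surely,
$$\sum_{i<n}t(f^i(\Gamma))\leq A+N+\kappa_0=O(\sqrt n).$$
In view of (\ref{mean}), it follows that $\E\,t(\Gamma)=O(1/\sqrt n)$. $\Box$

\section{Boundedness}

\noindent{\bf Proof of Proposition \ref{main}: } Some critical component $C$ of $f$ is not preperiodic. If $C$ is the image of another critical component under a positive iterate, we replace it by that component. This process terminates, since no component can recur. Thus we may assume that $C$ satisfies the hypotheses of Lemma \ref{tangent}. Write $C_a=f^a(C)$. By Lemma \ref{bdd}, we reach a contradiction once we show that $\deg C_a$ is bounded.

Choose $l\geq 1$ so that every critical component whose orbit contains some $C_j$ is mapped to $C_l$ by a positive iterate. Then $C_j$ is not critical for $j\geq l$. Set $D=f^{-l}(C_l)$, and fix $a>l$. By (\ref{degree}), the number of points of $D$ in the fiber of $f^a$ over a general point of $C_a$, counted with multiplicity, is
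$$e_a=d^{Nl}\deg(f^{a-l}|_{C_l})=d^{(N-1)a}\;\frac{d^l\deg C_l}{\deg C_a}.$$

Let $B_1,\ldots,B_p$ be the components of $f^{-a}(C_a)$ not contained in $D$. Since $C$ is not preperiodic, neither is any $B_j$, and a relation $f^\alpha(B_j)=C_\beta$ forces $\alpha=\beta$. If $B_j$ were an iterated image or preimage of a critical component, it would follow from the choice of $l$ that $f^l(B_j)=C_l$, which is excluded. Thus each $B_j$ satisfies the hypotheses of Lemma \ref{tangent}, and $f^a$ is \'etale at its general point.

Let $\ell_0$ be the line field $\ker Df$ along $C$, and for $1\leq j\leq p$ let $\ell_j$ be any line field tangent to $B_j$. Given $\epsilon>0$, Lemma \ref{tangent} provides sets $\Sigma_j$ and functions $t_j$ with $\E\,t_j\leq\epsilon$, for $0\leq j\leq p$. Choose a proper closed subset $T\subset C_a$, containing every $f^a(\Sigma_j)$ and the singular locus of $C_a$, such that for $y\in C_a\setminus T$:
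\begin{itemize}
\item the fiber $f^{-a}(y)$ has exactly $e_a$ points on $D$, counted with multiplicity;
\item $f^a$ is \'etale at the other points of this fiber;
\item at the points of this fiber which lie on $C$, the hypersurface $C$ is smooth and $f^a|_C$ is an immersion.
\end{itemize}
Set $\Sigma=f^{-a}(T)$. At the points of $C\setminus\Sigma$, the derivative $Df^a$ has kernel $\ell_0$, and its image is the tangent space of $C_a$.

Let $Z$ be a place of $\Gamma$ centered in $C\setminus\Sigma$, and let $Z_a$ be its image, a place of $f^a(\Gamma)$. Call $Z$ {\em good} if $\Gamma$ is transverse to $\ell_0$ at $Z$, and every place of $\Gamma$ over $Z_a$ is centered in $D$.

We claim that most such places are good. Suppose that $\Gamma$ is transverse to $\ell_0$ at $Z$. Then $Df^a$ maps the tangent hyperplane of $\Gamma$ isomorphically onto that of $C_a$. Hence the branch of $f^a(\Gamma)$ at the general point of $Z_a$ is smooth and tangent to $C_a$. If $Z$ is not good, some place $Z'$ over $Z_a$ is centered outside $D$, and so in some $B_j\setminus\Sigma_j$. Since $f^a$ is \'etale there, $\Gamma$ is tangent to $B_j$ at $Z'$, and $Z'$ is counted by $t_j(\Gamma)$. The places over $Z_a$ have total size at most $\deg(f^a|_\Gamma)\,|Z'|\leq d^{Na}|Z'|$. Therefore the places centered in $C\setminus\Sigma$ which are not good have total size at most
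$$t_0(\Gamma)+d^{Na}\sum_{j=1}^pt_j(\Gamma).$$
Let $c$ be the constant of Lemma \ref{many}, which does not depend on $\Sigma$. By that lemma, (\ref{mean}) and Markov's inequality, one of $\Gamma,f(\Gamma),\ldots,f^{2N}(\Gamma)$ has a good place with probability at least
\begin{equation} \label{prob}
1-(2N+1)(1+p\,d^{Na})\,\epsilon/c.
\end{equation}

Suppose that $\Gamma$ has a good place $Z$. Take a general point of $Z_a$, with image $y\in C_a\setminus T$, and a nearby general point $y'$ on the corresponding branch of $f^a(\Gamma)$. Then $y'$ has $\deg(f^a|_\Gamma)$ distinct preimages in $\Gamma$, and all of them are close to $f^{-a}(y)\cap D$. It follows that $\deg(f^a|_\Gamma)\leq e_a$, or equivalently, by (\ref{degree}),
$$\frac{\deg f^a(\Gamma)}{\deg\Gamma}\geq\frac{\deg C_a}{d^l\deg C_l}.$$
If instead $f^j(\Gamma)$ has a good place, with $j\leq 2N$, then (\ref{step}) gives
$$\frac{\deg f^a(\Gamma)}{\deg\Gamma}\geq d^{-Nj}\,\frac{\deg f^{a+j}(\Gamma)}{\deg f^j(\Gamma)}\geq\frac{\deg C_a}{d^{2N^2+l}\deg C_l}.$$
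Letting $\epsilon\to 0$ in (\ref{prob}), we see that the inequality between the outer terms holds almost surely. The second part of (\ref{mean}) now yields
$$\deg C_a\leq d^{2N^2+l}\deg C_l$$
for every $a>l$, as required. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{periodic}: } Suppose that $f_k$ has a finite union of cycles of hypersurfaces whose total degree tends to infinity. If the number of these hypersurfaces tends to infinity, they form a test sequence. Otherwise their periods are bounded. By (\ref{step}), the least degree in the cycle of the largest one then tends to infinity, and these cycles form a test sequence. By Proposition \ref{main}, almost all $f_k$ are postcritically finite or fibered. $\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{pcf}: } Suppose that the $f_k$ are postcritically finite, with $\deg P_{f_k}\to\infty$. Then $f$ is not postcritically finite. Since the critical divisor has fixed degree, we may choose critical components $\Gamma_k$ whose orbits have total degree tending to infinity. Let $T_k$ be the preperiod of $\Gamma_k$.

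If the total degree of the cycle of $f_k^{T_k}(\Gamma_k)$ tends to infinity, we obtain a test sequence as in the previous proof. If it is bounded, then $T_k\to\infty$ by (\ref{step}), and the hypersurfaces $f_k^i(\Gamma_k)$ with $0\leq i<T_k$ form a test sequence. In either case $f$ is fibered, by Proposition \ref{main}, and hence so are almost all $f_k$. $\Box$

\bigskip
\noindent{\bf Proof of Corollary \ref{special}: } The variety $\cal Z$ is defined over a countable algebraically closed field $\field_0\subset\C$. Choose postcritically finite $f_k\in\cal Z$ which eventually leave every proper subvariety defined over $\field_0$, so that $f$ is a generic point of $\cal Z$ over $\field_0$. If $\deg P_{f_k}$ has a finite limit, then all maps in $\cal Z$ are postcritically finite, since a bound on $\deg P_f$ is a closed condition defined over ${\mathbb Q}$. Otherwise $f$ is fibered, by the proof of Theorem \ref{pcf}. The cover and the fibration spread out over a variety dominating $\cal Z$, whose image contains a dense open set. $\Box$

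\end{document}
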